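\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem*{MT}{Theorem}
\newtheorem*{GS}{Criterion of Guralnick and Saxl}
\newtheorem*{GKR}{Criterion of Goursat, Kolchin, and Ribet}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\Pv}{P^{\vee}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
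\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Symp}{\mathrm{Sp}}

\title[Monodromy of Hecke eigensheaves]{Monodromy of Hecke eigensheaves on arbitrary
curves and Gaussian values of cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14D24, 14D05, 11F70}
\keywords{Hecke eigensheaf, monodromy group, wobbly divisor, random wave conjecture}

\begin{document}

\begin{abstract}
We determine the monodromy group of Drinfeld's rank two Hecke eigensheaf for every curve
of genus $g\geq 3$, in every characteristic other than two, and for every irreducible
$\SL_2$-local system that is not dihedral.
It is the symplectic, orthogonal, or special orthogonal group of degree $2^{3g-3}$.
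From this we obtain the large $q$ form of the random wave conjecture for all function
fields of odd characteristic: as $q\to\infty$, the values of everywhere unramified,
geometrically non-dihedral cusp forms on very stable bundles have the moments of
independent Gaussians in all orders below $2^{3g-3}$, uniformly in the curve and the forms.
\end{abstract}
\maketitle

\section*{Introduction}

A cusp form is expected to look like a random function.
Berry proposed this in 1977 for eigenfunctions of chaotic systems~\cite{Berry}, and Hejhal
and Rackner made the precise conjecture that the values of Maass forms of large eigenvalue
become Gaussian~\cite{HR}.
This random wave conjecture has an analog for the function field of a curve $C$ of genus
$g$ over $\F_q$.
There, an everywhere unramified cusp form on $\PGL_2$ is a function on rank two vector
bundles on $C$.
Drinfeld showed that it is the trace function of a perverse sheaf $\Aut_\sigma$, the Hecke
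eigensheaf of a rank two local system $\sigma$ on $C$~\cite{Dr}.
By Deligne's equidistribution theorem~\cite{De}, the distribution of its values for large
$q$ is governed by the monodromy group of $\Aut_\sigma$.

Much is known about the singularities of this sheaf.
Laumon showed that its characteristic variety lies in the nilpotent cone, and he recorded
Deligne's computation that its generic rank is $2^{3g-3}$~\cite[\S5.5]{La}.
Thus $\Aut_\sigma$ is a local system on the {\sl very stable} bundles, those with no
nonzero nilpotent Higgs field.
The other bundles are {\sl wobbly}, and Pal and Pauly described the components of the
divisor that they form~\cite{PP}.
Donagi, Pantev, and Simpson studied the eigensheaves in genus two, including their local
monodromy, using nonabelian Hodge theory~\cite{DPS}.
Sawin used characteristic cycles to bound the largest value of a newform over
$\F_q(T)$~\cite{Sa}.
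These works do not determine the global monodromy group.
To say something about a given cusp form on a given function field, one must find this
group without assuming that the curve or $\sigma$ is general, or that the characteristic
is large.

Let $\sigma$ be an $\ell$-adic local system of rank two on $C$ with trivial determinant.
It is {\sl primitive} if it is geometrically neither reducible nor dihedral, so that its
geometric monodromy group is $\SL_2$ or is binary tetrahedral, octahedral, or icosahedral.
A cuspidal Hecke eigenform is primitive if its local system is.
For a line bundle $\Lambda$, write $\calA_\sigma$ for the local system given by
$\Aut_\sigma$ on the very stable bundles of determinant $\Lambda$.
Set $N:=2^{3g-3}$, and let $\mu_j$ be the $j$th moment of a standard Gaussian.

\begin{MT}
Let $C$ be any smooth projective geometrically connected curve of genus $g\geq 3$ over a
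field of characteristic other than two, and let $\Lambda$ be any line bundle on $C$.
\begin{enumerate}
\item If $\sigma$ is primitive, then the geometric monodromy group of $\calA_\sigma$ is
 $\Symp_N$ when $g$ is even, $\Or_N$ when $g$ is odd and $\deg\Lambda$ is even, and $\SO_N$
 when both are odd.
\item If $\sigma_1,\dotsc,\sigma_\kappa$ are primitive and no two differ by a quadratic
 twist, then the geometric monodromy group of $\bigoplus_i\calA_{\sigma_i}$ has identity
 component $\Symp_N^\kappa$ or $\SO_N^\kappa$.
\item Suppose that the field is $\F_q$, with $q$ large in terms of $g$.
 Let $f_1,\dotsc,f_\kappa$ be primitive everywhere unramified cusp forms on $\PGL_2$, no
 two differing by a quadratic twist.
 Each can be scaled to be real with mean square $1$ on the set $U$ of very stable bundles
 over $\F_q$ with determinant $\Lambda$.
 Then for $0\leq j_1,\dotsc,j_\kappa<N$,
 \[
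  \frac{1}{|U|}\sum_{E\in U} f_1(E)^{j_1}\dotsb f_\kappa(E)^{j_\kappa}
  \ =\ \mu_{j_1}\dotsb\mu_{j_\kappa}\ +\ O(q^{-1/2})\,,
 \]
 and the implied constant depends only on $g$ and $\kappa$.
\end{enumerate}
\end{MT}

By Part (3), when $q\to\infty$ and then $g\to\infty$, the values of the $f_i$ become
independent standard Gaussians.
This is the random wave conjecture in the large $q$ limit; we make no claim for fixed $q$.
Part (1) includes hyperelliptic curves, characteristic three, and local systems $\sigma$
with finite image.
Its hypothesis on $\sigma$ cannot be weakened, as $\calA_\sigma$ is reducible when $\sigma$
is dihedral (Remark~\ref{R:dihedral}).

We follow the strategy of Deligne~\cite{De} and Katz~\cite{KaT}, which combines
irreducibility with a local monodromy that fixes a subspace of small codimension.
Two geometric facts make it work on an arbitrary curve.
The first is that the wobbly divisor does not degenerate in codimension one, for any curve
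in any odd characteristic.
The second is that near a certain locus of codimension two, $\calA_\sigma$ has the
$(g{+}1)$st symmetric power sheaf of $\sigma$ as a subquotient.
This rules out imprimitive monodromy.

Section~\ref{S:MG} collects the group theory that we need, and Section~\ref{S:HE} recalls
Drinfeld's construction.
We study the wobbly divisor in Section~\ref{S:WD}, where we reduce to the complex numbers.
Section~\ref{S:LM} computes local monodromy in codimensions one and two.
Parts (1) and (2) are proved in Section~\ref{S:BM}, and Part (3) in Section~\ref{S:CF}.

\section{Monodromy groups}\label{S:MG}

The {\sl monodromy group} of a local system is the Zariski closure of the image of the
geometric fundamental group.
We fix an isomorphism $\Ql\simeq\C$.
A representation is {\sl primitive} if it is irreducible and is not a direct sum of two or
more nonzero subspaces, called {\sl blocks}, that are permuted by the group.
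It is {\sl tensor indecomposable} if the image does not lie in $\GL(V_1)\otimes\GL(V_2)$
with both $\dim V_i>1$.
The {\sl drop} of a linear map $\tau$ is the rank of $\tau-1$.

\subsection{Two criteria}
The first is a special case of~\cite[Theorem~7.1]{GS}.

\begin{GS}
Let $N\geq 64$, and let $G\subset\GL_N(\C)$ be closed, primitive, and tensor
indecomposable, with an element of drop $1$ or $2$.
Then either $G$ contains a conjugate of $\SO_N$ or $\Symp_N$, or $G$ is conjugate to a
subgroup of $\C^\times\cdot S_{N+1}$, with $S_{N+1}$ in its reflection representation.
\end{GS}

The second is a special case of~\cite[Proposition~1.8.2]{KaE}.

\begin{GKR}
Let $N\geq 64$, and let $V_1,\dotsc,V_\kappa$ be local systems of rank $N$, each with
monodromy group $\Symp_N$, $\SO_N$, or $\Or_N$.
If no two differ by a twist of rank one, then the identity component of the monodromy group
of $\bigoplus_i V_i$ is the product of those of the $V_i$.
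\end{GKR}

We will also need to recognize some primitive representations.

\begin{lemma}\label{L:tensor}
If $A$ acts primitively on $V\simeq\C^2$ and $A'$ acts primitively on $V'$, then
$A\times A'$ acts primitively on $V\otimes V'$.
\end{lemma}

\begin{proof}
Take a system of blocks.
The sum of the blocks in an $A$-orbit has the form $V\otimes V'_j$, and $A'$ permutes the
$V'_j$.
Hence $A$ is transitive on the blocks.
Let $A_0\subset A$ be the stabilizer of a block and $\rho$ an irreducible $A_0$-submodule
of that block.
The module induced from $\rho$ embeds in $V\otimes V'$, so it is $V^{\oplus c}$, where $c$
is the multiplicity of $\rho$ in $V$.
If $\dim\rho=1$, then either $c=1$ and $V$ is induced, or $c=2$ and $A_0$ is a subgroup of
index four acting by scalars.
Both contradict the primitivity of $V$.
Thus $\dim\rho=2$, $c=1$, and $A_0=A$.
\end{proof}

\subsection{Symmetric powers}
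Let $C^{(j)}$ be the variety of effective divisors of degree $j$.
Let $\sigma^{(j)}$ be the sheaf of $S_j$-invariants in the direct image of
$\sigma^{\boxtimes j}$ under $C^j\to C^{(j)}$.
Its stalk at a reduced divisor $Z$ is $\sigma_Z:=\bigotimes_{x\in Z}\sigma_x$.
Over $\C$, write $\pi:=\pi_1(C)$.
The fundamental group of the reduced divisors acts on $\sigma_Z$ through its quotient
$\pi^j\rtimes S_j$.

\begin{lemma}\label{L:series}
Let $L$ be a general line bundle of degree $j\geq g{+}1$ on a complex curve $C$.
The image in $\pi^j\rtimes S_j$ of the fundamental group of the reduced divisors in $|L|$
contains $S_j$, $[\pi,\pi]^j$, and $(\gamma,\gamma^{-1},1,\dotsc,1)$ for all
$\gamma\in\pi$.
If $\sigma$ is primitive, then this image acts irreducibly on $\sigma_Z$.
\end{lemma}

\begin{proof}
The reduced divisors form a topological fiber bundle over a Zariski open subset of
$\Pic^j$, so the image is a normal subgroup.
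The divisors with exactly one double point dominate $\Pic^j$, so the image contains a
transposition.
The normal closure of a transposition contains the stated elements.
If $\sigma$ is primitive, then it is irreducible on $[\pi,\pi]$.
\end{proof}

\section{Hecke eigensheaves}\label{S:HE}

We describe $\calA_\sigma$ as the cohomology of a family of hyperplanes.
Until Section~\ref{S:CF}, the ground field $k$ is algebraically closed of characteristic
other than two, $g\geq 3$, and $\sigma$ is irreducible with trivial determinant.

\subsection{Drinfeld's construction}
Let $\omega$ be the canonical bundle of $C$.
As $\Aut_\sigma$ is unchanged by tensoring with a line bundle, we may assume that
$\Lambda=\omega\otimes M$, where $n:=\deg M$ is $6g$ or $6g{+}1$.
Set
\[
  P\ :=\ |M|\ \subset\ C^{(n)}\,,\qquad r\ :=\ \dim P\ =\ n-g\,,\qquad
  \calK\ :=\ \sigma^{(n)}|_P\,.
\]
By Serre duality, $H^0(M)^*=\Ext^1(M,\omega)$.
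A point $e$ of the dual projective space $\Pv$ therefore gives both a hyperplane
$H_e\subset P$ and an extension $0\to\omega\to E_e\to M\to 0$.
Let $I\subset P\times\Pv$ be the incidence variety, with projections $p$ and $p^\vee$.
The {\sl Radon transform} of $\calK$ is $\calF:=Rp^\vee_*\,p^*\calK[2r{-}1]$.
We use the following facts.
\begin{enumerate}
\item[(a)] $H^*(P,\calK)=0$. This is Deligne's vanishing theorem~\cite[Appendix]{Dr}.
\item[(b)] Up to a shift, $\calF$ is the pullback of $\Aut_\sigma$ along
 $e\mapsto E_e$~\cite{Dr,La}.
\item[(c)] The Radon transform of an irreducible perverse sheaf with no cohomology is an
 irreducible perverse sheaf, and it determines the original sheaf~\cite{Br}.
\end{enumerate}

\subsection{Wobbly bundles}
For an effective divisor $B$ of degree $1\leq a\leq n/2$, let
$\langle B\rangle\subset\Pv$ be the annihilator of $H^0(M(-B))$.
It has dimension $a{-}1$, as $n-a>2g-2$.
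Put $m:=n-2a$ and
\begin{align*}
 Y_m\ &:=\ \{(B,Z)\in C^{(a)}\times C^{(m)} \mid 2B+Z\in P\}\,,\\
 X_m\ &:=\ \{(B,Z,e)\mid (B,Z)\in Y_m,\ e\in\langle B\rangle\}\,.
\end{align*}
One of $a$ and $m$ exceeds $2g{-}2$, and multiplication by $2$ on $\Pic$ is \'etale.
Hence $(B,Z)\mapsto 2B+Z$ is a smooth map to $\Pic^n$.
It follows that $Y_m$ is smooth of dimension $a+m-g$ and $X_m$ is smooth of dimension
$r{-}1$.
Let $W_m\subset\Pv$ be the image of $X_m$, and set $X:=\bigsqcup_m X_m$ and
$W:=\bigcup_m W_m$.

\begin{lemma}\label{L:wobbly}
The bundle $E_e$ is very stable if and only if $e\notin W$.
The map from $\Pv\smallsetminus W$ to the very stable bundles of determinant $\Lambda$ is
smooth and surjective.
Its fiber over $E$ is the set of nowhere vanishing sections in the projective space of
$H^0(E\otimes\omega^{-1})$, which has dimension $n-4g+3$.
\end{lemma}

\begin{proof}
A bundle $E$ of determinant $\omega\otimes M$ is wobbly exactly when it has an invertible
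subsheaf $A$ with $A^2\otimes M^{-1}$ effective.
For $E=E_e$, such an $A$ has degree at least $n/2>\deg\omega$, so it maps onto some
$M(-B)\subset M$.
The subsheaf $M(-B)$ lifts to $E_e$ if and only if $e\in\langle B\rangle$.
This gives the first statement.
A very stable bundle $E$ is stable, and $E\otimes\omega^{-1}$ has slope at least $2g{+}1$.
So $E\otimes\omega^{-1}$ is globally generated and has no $H^1$, which gives the rest.
\end{proof}

The proof of the next lemma uses the local decomposition from Deligne's proof of (a).

\begin{lemma}\label{L:acyclic}
Let $(D,e)\in I$, and suppose that there is no $(B,Z,e)\in X$ with $D=2B+Z$.
Then $p^*\calK$ is universally locally acyclic over $\Pv$ at $(D,e)$.
The same holds for a family $(C,M,\sigma)$ over a base.
\end{lemma}

\begin{proof}
On the strict henselization at $D$ we may take $\sigma$ to be constant.
Then $\sigma^{(n)}$ is the sum over $i$ of the direct images of the constant sheaf under the
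finite maps
\[
  \mathrm{add}_i\ \colon\ C^{(i)}\times C^{(n-i)}\ \longrightarrow\ C^{(n)}\,.
\]
So it suffices to show that each $\mathrm{add}_i$ is transverse to $H_e$ at every point
$(D',D'')$ over $D$.
Let $B:=\min(D',D'')$, so that $2B\leq D$.
By the product rule, the cokernel of the differential of $\mathrm{add}_i$ is the quotient
$H^0(M|_B)$ of $T_DC^{(n)}=H^0(M|_D)$.
The space $H^0(M)$ surjects onto it.
So does $\ker e$, as $B=0$ or $e\notin\langle B\rangle$.
\end{proof}

This proof also shows that each $P_i:=\mathrm{add}_i^{-1}(P)$ is smooth of dimension $r$.
Hence $\calK[r]$ is the intersection complex of its generic local system.
For $e\notin W$, the same holds for $\calK|_{H_e}[r{-}1]$.
By (a), the weak Lefschetz theorem, and duality, $H^j(H_e,\calK)$ then vanishes for
$j\neq r{-}1$.
By Lemma~\ref{L:acyclic}, the spaces
\[
   \calV_e\ :=\ H^{r-1}(H_e,\calK)
\]
form a local system $\calV=\calV_\sigma$ on $\Pv\smallsetminus W$.
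By (b) and Lemma~\ref{L:wobbly}, $\calV_\sigma$ and $\calA_\sigma$ have the same monodromy
group, and likewise for direct sums.
As $\sigma$ is symplectic, Poincar\'e duality gives a perfect pairing on $\calV$ of sign
\begin{equation}\label{Eq:sign}
   (-1)^n(-1)^{r-1}\ =\ (-1)^{g+1}\,.
\end{equation}

For completeness, we verify Deligne's formula for the rank.

\begin{lemma}\label{L:rank}
Over $\C$, the rank of $\calV$ is $N=2^{3g-3}$.
\end{lemma}

\begin{proof}
By (a), the rank is $(-1)^r\sum_i\chi_i$, where $\chi_i$ is the Euler characteristic of
$P_i\smallsetminus \mathrm{add}_i^{-1}(H_e)$.
Let $x$ and $\theta$ be the usual classes on $C^{(i)}$.
Its total Chern class is $(1+x)^{i-g+1}\exp(-\theta/(1+x))$, and the direct image of
$F(x)$ in $\Pic^i$ is $\Res F(x)\,x^{g-i-1}\exp(\theta/x)\,dx$~\cite[Ch.~VII, VIII]{ACGH}.
Let $y$ be the class $x$ on $C^{(n-i)}$.
Now $P_i$ is the preimage of a translate of the antidiagonal in $\Pic^i\times\Pic^{n-i}$,
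its normal bundle is trivial, and $H_e$ cuts it in a smooth divisor of class $x+y$.
Therefore
\[
 \chi_i\ =\ \Res\ \Bigl(\frac{x}{1+x}\Bigr)^{g-i-1}\Bigl(\frac{y}{1+y}\Bigr)^{g-n+i-1}
 \Bigl(\frac{1}{x(1+x)}+\frac{1}{y(1+y)}\Bigr)^g\frac{dx\,dy}{1+x+y}\,.
\]
With $u=x/(1+x)$ and $v=y/(1+y)$, this is the coefficient of $u^iv^{n-i}$ in
\[
   \frac{\bigl(v(1-u)^2+u(1-v)^2\bigr)^g}{(1-u)(1-v)(1-uv)}\,.
\]
So $\sum_i\chi_i$ is the coefficient of $u^n$ in $(2u)^g(1-u)^{2g-3}/(1+u)$, which is
$(-1)^r2^{3g-3}$.
\end{proof}

\section{The wobbly divisor}\label{S:WD}

We show that a general line meets $W$ in the same way for every curve and in every
characteristic other than two.
This lets us transfer monodromy groups from characteristic zero.

For $(B,Z,e)\in X_m$, let $s$ and $z$ be equations of $B$ and $Z$, and put
$b:=s^2z\in H^0(M)$.
Any derivative of $b$ along $X_m$ vanishes on $B$, and so it is killed by $e$.
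Differentiating $e(b)=0$ gives
\begin{equation}\label{Eq:contact}
   \dot e(b)\ =\ 0\qquad\mbox{for every tangent vector to $X_m$.}
\end{equation}

Suppose that $B+Z$ is reduced, and write $B=x_1+\dotsb+x_a$ and $D:=2B+Z$.
For a divisor near $D$, let $t_j$ be the discriminant of its two points near $x_j$.
As $2\neq 0$, the differential $dt_j$ on $P$ is a nonzero multiple of evaluation at $x_j$.
Thus $t_1,\dotsc,t_a$ are part of a system of \'etale coordinates on $P$.
Locally, $Y_m$ is their zero locus, with tangent space $s\cdot H^0(M(-B))/\langle b\rangle$,
and $X_m$ is its projectivized conormal bundle.
After choosing local trivializations, we have $e(w)=\sum_j\alpha_j w(x_j)$ for some scalars
$\alpha_j$.

\begin{lemma}\label{L:Hessian}
Suppose that $B+Z$ is reduced.
Up to a nonzero scalar, the Hessian of $e$ on $Y_m$ at $D$ is the form
\[
   Q(u)\ =\ \sum_{j=1}^a \alpha_j\,\frac{u(x_j)^2}{z(x_j)}
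   \qquad\mbox{on}\quad H^0(M(-B))/\langle sz\rangle\,.
\]
The map $X_m\to\Pv$ is unramified at $(B,Z,e)$ if and only if $Q$ is nondegenerate.
If $0<B_0\leq B$ and $e$ is general in $\langle B_0\rangle$, then the radical of $Q$
consists of the $u$ that vanish on $B_0$, and it has dimension $h^0(M(-B-B_0))-1$.
\end{lemma}

\begin{proof}
The section $b+\epsilon su+\epsilon^2w$ keeps a double zero near $x_j$ modulo $\epsilon^3$
exactly when $4z(x_j)w(x_j)=u(x_j)^2$.
If this holds for all $j$, then $e$ takes the value $\epsilon^2Q(u)/4$ on it.
The second statement is the Hessian criterion for conormal varieties~\cite[\S3]{KaL}.
For the third, a general diagonal form is nondegenerate on any given subspace of a
coordinate space, because that subspace projects isomorphically onto some of the coordinates.
\end{proof}

\begin{definition}
A line $\lambda\subset\Pv$ is {\sl good} if the scheme $X\times_{\Pv}\lambda$ is finite and
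reduced, and it maps injectively to $\lambda$.
\end{definition}

\begin{lemma}\label{L:good}
If $m>g$, then $W_m$ has codimension at least two.
The map $\bigsqcup_{m\leq g}X_m\to\Pv$ is birational onto a hypersurface, and $W_m$ is
irreducible for $1\leq m\leq g$.
In particular, a general line is good.
\end{lemma}

\begin{proof}
If $m>g$, then $Z$ moves in a linear series, so the fibers of $X_m\to\Pv$ have positive
dimension.
Let $m\leq g$, so that $a\geq 2g{+}1$.
Then $Y_m$ is a projective bundle over the \'etale cover of $C^{(m)}$ that parametrizes
square roots of $M(-Z)$, and this cover is connected when $m\geq 1$.
At a general point of any component, $B+Z$ is reduced and $h^0(Z)=1$.
By Lemma~\ref{L:Hessian} with $B_0=B$, the map $X_m\to\Pv$ is generically unramified.

Let $e$ be a general point of a component of the image.
By~\eqref{Eq:contact}, for any $(B,Z,e)$ over $e$, the tangent hyperplane to $W$ at $e$ is
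the point $2B+Z$ of $P$.
This determines $B$ and $Z$, as $B+Z$ is reduced.
So the map is generically injective and unramified, and hence birational.
A general line avoids any given subset of codimension two and is transverse to a reduced
hypersurface.
\end{proof}

\begin{proposition}\label{P:lift}
Let $\sigma_1,\dotsc,\sigma_\kappa$ be as above, and let $\lambda$ be a good line.
Then each $\calV_{\sigma_i}$ is tame on $\lambda\smallsetminus W$.
There are a complex curve $C'$ of genus $g$, a general line bundle $M'$ of degree $n$, and
local systems $\sigma'_i$ with the same joint monodromy group as the $\sigma_i$, such that
the monodromy group of $\bigoplus_i\calV_{\sigma_i}$ on $\lambda\smallsetminus W$ equals, as
a linear group, the full monodromy group of $\bigoplus_i\calV_{\sigma'_i}$.
\end{proposition}

\begin{proof}
We may assume that $k$ is countable.
Lift $C$ to the Witt vectors of $k$, or keep it over $k$ if the characteristic is zero.
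Let $S$ be the spectrum of the strict henselization of the relative $\Pic^n$ at $M$.
Over $S$ we have the curve and the universal line bundle, and we choose a lift of $\lambda$.
The $\sigma_i$ extend over $S$ and have the same joint monodromy on the geometric generic
fiber, by the specialization theorem for proper smooth curves~\cite[X]{SGA1}.

The scheme $X$ is proper and smooth over $S$ of relative dimension $r{-}1$.
Its subscheme $X\times_{\Pv}\lambda$ is cut out by $r{-}1$ equations, which are transverse
on the closed fiber.
It is therefore finite \'etale over $S$, and its image $\lambda\cap W$ is a union of disjoint
sections.
By Lemma~\ref{L:acyclic}, the $\calV_{\sigma_i}$ are lisse on the complement of these
sections.
As $S$ is regular with generic point of characteristic zero, they are tame by Abhyankar's
lemma, and their joint monodromy is the same on the closed and geometric generic
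fibers~\cite[XIII]{SGA1}, \cite[\S8.17]{KaE}.

Embed the function field of $S$ in $\C$ to obtain $C'$, $M'$, and $\sigma_i'$.
The line remains good, so it meets $W$ only at smooth points of its divisorial part, and
transversally.
By Zariski's theorem, $\pi_1(\lambda\smallsetminus W)$ surjects onto
$\pi_1(\Pv\smallsetminus W)$.
\end{proof}

\section{Local monodromy}\label{S:LM}

In this section $k=\C$, the bundle $M$ is general, and $\sigma$ is primitive.
By Lemma~\ref{L:series}, $\calK[r]$ is irreducible.
By (c) and Lemma~\ref{L:rank}, $\calF$ is the intersection complex of $\calV$, and $\calV$ is
irreducible.
Let $V$ be a stalk of $\calV$ and $G\subset\GL(V)$ the monodromy group.

Both of our local computations rest on one form of the Picard--Lefschetz formula.

\begin{lemma}\label{L:Morse}
Let $D=2B+Z\in P$ with $B+Z$ reduced, and let $h$ be a holomorphic function on $P\times\C^c$
near $(D,0)$.
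Suppose that $dh=\sum_j\beta_j\,dt_j$ at this point with every $\beta_j\neq 0$, and that the
restriction of $h$ to $Y_m\times\C^c$ has a nondegenerate critical point there.
Then the vanishing cycles of $\calK$ for $h$ at $(D,0)$ are $\sigma_Z\otimes\varepsilon$ in a
single degree, where $\varepsilon$ is a line, and their monodromy is $(-1)^{r+c}$.
In a family of such data, $\varepsilon$ has monodromy in $\{\pm1\}$.
\end{lemma}

\begin{proof}
Let $\calL_j$ be the anti-invariant part of the direct image of the constant sheaf from the
double cover $u_j^2=t_j$.
Since $\wedge^2\sigma$ is trivial, near $D$ we have
\[
   \calK\ \simeq\ \sigma_Z\otimes\bigotimes_{j=1}^a
   \bigl(\Sym^2\sigma_{x_j}\oplus\calL_j\bigr)\,.
\]
The vanishing cycles of $\bigotimes_{j\in J}\calL_j$ are a summand of those of the constant
sheaf on the smooth cover obtained by adjoining $u_j$ for $j\in J$.
If $J$ omits an index, then $h$ is a submersion on this cover.
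Otherwise $h$ has a nondegenerate critical point in $r+c$ variables.
Its vanishing sphere is reversed by each reflection $u_j\mapsto-u_j$, and it spans
$\varepsilon$.
\end{proof}

\subsection{Codimension one}
For $m\leq g$ with $m\equiv n\bmod 2$, a {\sl meridian of type $m$} is the image in $G$ of a
small loop about a general point of a component of $W_m$, joined to the base point by any
path.
The meridians generate a dense subgroup of $G$.
For a meridian $\tau$, let $\Phi_\tau$ be the image of $\tau-1$.

\begin{proposition}\label{P:meridian}
A meridian $\tau$ of type $m$ has drop $2^m$.
It is unipotent if $r$ is even, and it is an involution if $r$ is odd.
Its centralizer in $G$ acts primitively on $\Phi_\tau$.
\end{proposition}

\begin{proof}
Let $e$ be general in a component of $W_m$, let $(B,Z,e)$ be the unique point of $X$ over it,
and let $e+he_1$ be a transverse disc with coordinate $h$.
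As $\calF$ is an intersection complex, its vanishing cycles on this disc are $\Phi_\tau$.
By proper base change and Lemma~\ref{L:acyclic}, they come from the single point $D=2B+Z$ of
$H_e$.
Near $D$, the family of hyperplanes is $P$ with the function $h=-e/e_1$.
By Lemmas~\ref{L:Hessian} and~\ref{L:Morse}, $\Phi_\tau=\sigma_Z\otimes\varepsilon$, and
$\tau$ acts on it by $(-1)^r$.
This proves the first two statements.

Now move $e$ in a dense open subset of its component.
The fundamental group of the punctured normal bundle centralizes $\tau$, and up to signs it
acts on $\Phi_\tau$ through $\pi^m\rtimes S_m$.
By the description of $Y_m$ in the proof of Lemma~\ref{L:good}, its image contains
$(\pi')^m$, where $\pi'$ is the kernel of $\pi\to H_1(C,\Z/2)$.
Inspecting the four possible monodromy groups of $\sigma$ shows that $\sigma$ is still
primitive on $\pi'$.
The last statement follows from Lemma~\ref{L:tensor}.
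\end{proof}

\subsection{Codimension two}
When $r$ is odd, the largest type of a meridian is $g{-}1$, and the next locus $W_{g+1}$ has
codimension two.

\begin{proposition}\label{P:pencil}
Suppose that $r$ is odd.
There is a set $T$ of meridians of type $g{-}1$, stable under conjugation by the group
$\Delta$ that it generates, such that the $\Delta$-module $V$ has an irreducible subquotient
$\Psi=(\C^2)^{\otimes(g+1)}$ with the following property.
Each $\tau\in T$ acts on $\Psi$ by a nonscalar involution of the tensor product of two of the
factors, tensored with the identity of the others, and every pair of factors occurs.
\end{proposition}

\begin{proof}
Take $m=g{+}1$, so that $a=(r{-}1)/2\geq 2g{+}1$.
Let $B\in C^{(a)}$ and $e_0\in\langle B\rangle$ be general.
Then $L:=M(-2B)$ is a general line bundle of degree $g{+}1$.
A dimension count in $\Pic^{g+1}$ shows that $|L|$ is a pencil without base points, and that
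each of its nonreduced members has just one double point.
There are $4g$ such members, by the Riemann--Hurwitz formula.
They are disjoint from $B$, because $B$ moves in a very ample series without changing $L$.
Let $\Gamma:=2B+|L|$, a line in $P$.

We first describe $W$ near $e_0$.
By Terracini's lemma, the tangent space to $W_{g+1}$ at $e_0$ is the annihilator of $\Gamma$.
As $e_0$ is general, any point $(B',Z',e_0)\in X$ lies on a smooth subvariety of $X$ mapping
submersively to $W_{g+1}$.
By~\eqref{Eq:contact}, $2B'+Z'\in\Gamma$.
Since also $e_0\in\langle B'\rangle$, either $B'=B$, or $B'=B+x$ where $2x+Z'$ is a nonreduced
member of $|L|$.
In the second case $h^0(M(-B'-B))=h^0(L(-x))=1$, so $X_{g-1}\to\Pv$ is unramified there by
Lemma~\ref{L:Hessian}.
Thus, near $e_0$, the locus $W$ consists of $4g$ smooth branches of $W_{g-1}$ through
$W_{g+1}$, and their tangent hyperplanes are distinct points of $\Gamma$.

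Let $\Pi=\{e_0+\xi e_1+\eta e_2\}$ be a general plane through $e_0$, and let $\calG$ be the
restriction of $\calF$ to $\Pi$, shifted to be perverse.
Near the origin, $W\cap\Pi$ is a union of $4g$ smooth curves with distinct tangents.
The local fundamental group of its complement is that of the complement of the $4g$ tangent
lines.
Let $\Delta$ be its image in $G$, and $T$ the set of conjugates in $\Delta$ of the $4g$
meridians.

Next we compute the vanishing cycles of $\calG$ at the origin for a general linear function
$h=\eta-\zeta\xi$.
Put $e':=e_1+\zeta e_2$.
Over $\Pi$, the incidence variety has equation
\[
   e_0+\xi e'+he_2\ =\ 0\,.
\]
Points of $H_{e_0}\smallsetminus\Gamma$ contribute nothing, by Lemma~\ref{L:acyclic}.
Where $e'\neq 0$ we may solve for $\xi$, so that the family is a product over the $h$-line
and again contributes nothing.
There remains the one point $D=2B+Z$ of $\Gamma$ at which $e'$ vanishes.
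Near it, the incidence variety is $P\times\C$, with $h=-(e_0+\xi e')/e_2$.
By Lemma~\ref{L:Hessian}, the radical of the Hessian of $e_0$ on $Y_{g+1}$ is the tangent line
to $\Gamma$, and $de'$ is nonzero on that line.
So Lemma~\ref{L:Morse} applies with $c=1$.
The vanishing cycles are $\sigma_Z\otimes\varepsilon$, and their monodromy under scaling of
$h$ is $(-1)^{r+1}=1$.
As $h$ varies, they are therefore pulled back from a local system
$\Psi=\sigma^{(g+1)}\otimes\varepsilon$ on an open subset of $\Gamma$.
It is irreducible, by Lemma~\ref{L:series}.

These vanishing cycles form the generic local system of the Fourier--Sato transform of the
specialization $\nu\calG$ of $\calG$ at the origin, and this transform is an exact equivalence
on monodromic perverse sheaves~\cite{Br,KS}.
So the inverse transform of the intersection complex of the pullback of $\Psi$ is a
composition factor of $\nu\calG$.
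Up to constant local systems, its generic part is again $\Psi$.
Indeed, let $\overline\Psi$ be the middle extension of $\Psi$ to $\Gamma$.
Up to terms independent of $v$, the stalk of the inverse transform at a vector $v$ is the
compactly supported cohomology of the half-space $\{h\mid\operatorname{Re}h(v)<0\}$.
This is a bundle of open half-planes over $\Gamma\smallsetminus\{v^\perp\}$, and
$R\Gamma_c(\Gamma\smallsetminus\{v^\perp\},\overline\Psi)$ differs from the constant
$R\Gamma(\Gamma,\overline\Psi)$ by the stalk $\Psi_{v^\perp}$.

The generic local system of $\nu\calG$ is the $\Delta$-module $V$, so $\Psi$ is a subquotient
of $V$.
The $4g$ meridians correspond to loops in $\Gamma$ about the nonreduced members of $|L|$.
Up to sign, each acts on $\Psi$ by a conjugate of a transposition in
$\pi^{g+1}\rtimes S_{g+1}$.
Every pair of factors occurs, since $\Delta$ permutes the factors by all of $S_{g+1}$.
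\end{proof}

\section{Hecke eigensheaves have maximal monodromy}\label{S:BM}

By Lemma~\ref{L:good}, the generic line in $\Pv$ is good, and by Bertini's theorem it has the
same monodromy group as $\Pv\smallsetminus W$.
So Parts (1) and (2) of the Theorem follow from the next statement.

\begin{theorem}\label{Th:line}
Let $\lambda$ be any good line and $\sigma$ primitive.
On $\lambda\smallsetminus W$, the monodromy group of $\calV_\sigma$ is $\Symp_N$ if $g$ is
even, $\Or_N$ if $g$ is odd and $n$ is even, and $\SO_N$ if both are odd.
If $\sigma_1,\dotsc,\sigma_\kappa$ are primitive and the $\Sym^2\sigma_i$ are pairwise
nonisomorphic, then the monodromy group of $\bigoplus_i\calV_{\sigma_i}$ has identity
component $\Symp_N^\kappa$ or $\SO_N^\kappa$.
\end{theorem}

The hypothesis of Part (2) implies the one here, even over a field that is not closed.
For $\Sym^2\sigma_i$ is geometrically irreducible and special orthogonal.
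If two of these are geometrically isomorphic, then they differ by a character whose square
and cube are trivial.
They are then isomorphic, and as $\SO_3=\PGL_2$, the two $\sigma_i$ differ by a quadratic twist.

By Proposition~\ref{P:lift}, it is enough to prove Theorem~\ref{Th:line} for the full
monodromy group in the setting of Section~\ref{S:LM}, whose notation we keep.
We check the hypotheses of the criterion of Guralnick and Saxl in two lemmas.

\begin{lemma}\label{L:primitive}
The group $G$ is primitive.
\end{lemma}

\begin{proof}
If $r$ is even, then $G$ is topologically generated by unipotent elements.
It is connected and irreducible, and hence primitive.

Let $r$ be odd, and suppose that $V$ is a sum of two or more blocks, of common dimension $d$.
For a meridian $\tau$ of type $m$, the space $\Phi_\tau$ is its $(-1)$-eigenspace.
This is a direct sum indexed by the orbits of $\tau$ on the blocks, and the centralizer of
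$\tau$ permutes the summands.
By Proposition~\ref{P:meridian}, only one summand is nonzero.
So either $\tau$ preserves every block and $2^m\leq d$, or $\tau$ exchanges exactly two blocks
and $2^m=d$.
Some meridian moves a block, so $d\leq 2^{g-1}$, and the meridians of type $g{-}1$ force
$d=2^{g-1}$.
Hence some meridian of type $g{-}1$ exchanges two blocks.
As $W_{g-1}$ is irreducible, they all do.

Take $T$, $\Delta$, and $\Psi$ from Proposition~\ref{P:pencil}.
Suppose that $\tau,\tau'\in T$ act on disjoint pairs of factors of $\Psi$.
On $\Psi$, the product $\tau\tau'$ has order two and $(\tau-1)(\tau'-1)\neq 0$.
If $\tau$ and $\tau'$ exchanged disjoint pairs of blocks, then $(\tau-1)(\tau'-1)$ would vanish
on $V$.
If their pairs had exactly one block in common, then $(\tau\tau')^3=1$ on $V$, as each is the
identity on the blocks that it does not move.
So they exchange the same pair of blocks.

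Consider the graph on the two-element subsets of $\{1,\dotsc,g{+}1\}$ in which disjoint subsets
are adjacent.
As $g\geq 3$, it has no isolated vertex and at most three components.
Thus $T$ induces at most three transpositions of the blocks.
This set of transpositions is stable under conjugation by the group that it generates, so it
contains every transposition within an orbit.
Each $\Delta$-orbit therefore has at most three blocks.
Then every irreducible subquotient of $V$ under $\Delta$ has dimension at most
$3\cdot 2^{g-1}$, which is less than $\dim\Psi=2^{g+1}$.
This is a contradiction.
\end{proof}

\begin{lemma}\label{L:indecomposable}
The group $G$ is tensor indecomposable.
\end{lemma}

\begin{proof}
Suppose that $G\subset\GL(V_1)\otimes\GL(V_2)$ with both dimensions at least two.
If $\tau_1$ is not a scalar, then $\tau_1\otimes\tau_2$ has drop at least $\dim V_2$, as we see
by triangularizing $\tau_2$.
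There is a meridian of type $0$ or $1$.
It is nonscalar on one factor, say $V_1$, and so $\dim V_2=2$.
As $G$ is irreducible, some meridian is nonscalar on $V_2$, and so $\dim V_1\leq 2^g$.
Then $2^{3g-3}\leq 2^{g+1}$, which is false for $g\geq 3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:line}]
A meridian of type $0$ or $1$ has drop $1$ or $2$, and $N\geq 64$.
By Lemmas~\ref{L:primitive} and~\ref{L:indecomposable}, the criterion of Guralnick and Saxl
applies to $G$.

Suppose that $G\subset\C^\times\cdot S_{N+1}$.
Then $G$ has no nontrivial unipotent element, so $r$ is odd.
Let $\tau$ be a meridian of type $g{-}1$.
Its fixed space has dimension greater than $(N{+}1)/2$, so $\tau$ lies in $S_{N+1}$ and is a
product of $2^{g-1}$ disjoint transpositions.
Its centralizer permutes the corresponding $2^{g-1}$ lines, whose direct sum is $\Phi_\tau$.
This contradicts Proposition~\ref{P:meridian}.

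Hence, by~\eqref{Eq:sign}, $G=\Symp_N$ for even $g$, and $G$ is $\SO_N$ or $\Or_N$ for odd $g$.
If $g$ and $n$ are odd, then $r$ is even and $G$ is connected.
If $g$ is odd and $n$ is even, then a meridian of type $0$ is a reflection.

For the last statement, suppose that $\calV_{\sigma_1}\simeq\calV_{\sigma_2}\otimes\chi$ with
$\chi$ of rank one.
On both $\calV_{\sigma_i}$, each meridian has the eigenvalue $1$ with multiplicity at least
$N-2^g>N/2$.
So $\chi$ is trivial on meridians, and it is trivial.
The two intersection complexes $\calF$ are then isomorphic, and by (c) so are the two sheaves
$\calK$.
Comparing traces of the elements $(\gamma,\gamma^{-1},1,\dotsc,1)$ of Lemma~\ref{L:series}
gives $(\tr\sigma_1(\gamma))^2=(\tr\sigma_2(\gamma))^2$ for all $\gamma\in\pi$.
Thus $\Sym^2\sigma_1\simeq\Sym^2\sigma_2$, which was excluded.
The criterion of Goursat, Kolchin, and Ribet now gives the result.
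\end{proof}

\begin{remark}\label{R:dihedral}
Suppose that $\sigma$ is dihedral, so that it is induced from a connected \'etale double cover
$\widetilde C\to C$.
Then $\sigma^{(n)}$ is the direct image of a rank one local system on $\widetilde C^{(n)}$.
The preimage of $|M|$ in $\widetilde C^{(n)}$ has two connected components, which are exchanged
as $M$ varies.
So $\calV_\sigma$ is a sum of two local systems of equal rank, and Part (1) fails for $\sigma$.
\end{remark}

\section{Values of cusp forms}\label{S:CF}

We now prove Part (3).
Let $C$ and $M$ be defined over $\F_q$ with $q$ odd.
All implied constants depend only on $g$ and $\kappa$.

\subsection{Cusp forms as traces}
Let $f$ be a primitive everywhere unramified cusp form on $\PGL_2$.
Its local system $\sigma$ has trivial determinant and is pure of weight zero, by the Langlands
correspondence of Drinfeld and Lafforgue~\cite{Laf}.
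Let $a_f(D)$ be the trace of Frobenius on $\sigma^{(n)}$ at $D$, and let $\psi$ be a nontrivial
additive character of $\F_q$.
The Whittaker expansion~\cite{Dr} states that $f(E_e)$ is a nonzero constant times
\[
  \sum_{0\neq b\in H^0(M)}\psi(e(b))\,a_f(\operatorname{div}b)
  \ =\ q\sum_{D\in H_e(\F_q)}a_f(D)\ -\ \sum_{D\in P(\F_q)}a_f(D)\,.
\]
The last sum vanishes by (a).
By the trace formula, for $e\notin W$ the value $f(E_e)$ is a nonzero constant times
\[
   F(e)\ :=\ q^{-(r-1)/2}\,\tr(\mathrm{Frob}\mid\calV_e)\,.
\]
The normalized Frobenius preserves the pairing~\eqref{Eq:sign}.
Its eigenvalues have absolute value at most $1$ by~\cite{De}, and so exactly $1$ by duality.
Hence $F(e)$ is real and $|F(e)|\leq N$.

\subsection{Moments}
Let $F_i$ be the function attached to $f_i$, and let $0\leq j_i<N$.
By classical invariant theory, for $j<N$ the invariants of $\Symp_N$ or $\SO_N$ in the $j$th
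tensor power have a basis indexed by the perfect matchings of $j$ points.
There are $\mu_j$ of these, and they are fixed by every isometry, in particular by the
normalized Frobenius.

Let $\lambda$ be a good line defined over $\F_q$.
By Theorem~\ref{Th:line}, the geometric invariants of
$\bigotimes_i\calV_{\sigma_i}^{\otimes j_i}$ on $\lambda\smallsetminus W$ have dimension
$\prod_i\mu_{j_i}$, and the normalized Frobenius acts trivially on them.
This sheaf is tame by Proposition~\ref{P:lift}, and $|\lambda\cap W|=O(1)$.
So its $H^1_c$ has dimension $O(1)$, by the Grothendieck--Ogg--Shafarevich formula.
Deligne's theorem~\cite{De} gives
\begin{equation}\label{Eq:line}
  \sum_{e\in(\lambda\smallsetminus W)(\F_q)}\ \prod_iF_i(e)^{j_i}
  \ =\ q\prod_i\mu_{j_i}\ +\ O(q^{1/2})\,.
\end{equation}

The pairs $(C,M)$ of genus $g$ and degree $n$ form a bounded family over $\Z[1/2]$.
Goodness is a constructible condition, and by Lemma~\ref{L:good} it holds for a general line in
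{\sl every} member of this family.
So $W$, and likewise the set of lines that are not good, lies in a hypersurface of degree $O(1)$.
Each accounts for a proportion $O(1/q)$ of the rational points or lines.
Every point of $\Pv(\F_q)$ lies on the same number of lines, and $|F_i|\leq N$.
Averaging~\eqref{Eq:line} over lines, we find that the mean of $\prod_iF_i^{j_i}$ over
$(\Pv\smallsetminus W)(\F_q)$ is $\prod_i\mu_{j_i}+O(q^{-1/2})$.

Finally, let $E\in U$.
The sections of $E\otimes\omega^{-1}$ that vanish somewhere lie in a hypersurface of degree
$O(1)$.
By Lemma~\ref{L:wobbly}, $E$ is isomorphic to $E_e$ for $q^{n-4g+3}(1+O(1/q))$ rational points
$e$.
So the mean over $U$ obeys the same estimate.
In particular, each $F_i$ has mean square $1+O(q^{-1/2})$ on $U$, and rescaling to mean square
$1$ changes the moments by $O(q^{-1/2})$.
This proves Part (3). \qed

\end{document}
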